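\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{cor}[Theorem]{Corollary}
\newtheorem*{TheoremMain}{Theorem~\ref{Main}}

\theoremstyle{definition}
\newtheorem{ex}[Theorem]{Example}

\title{The Zone of a Circle Is Linear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The zone of a curve in an arrangement of $n$ lines is the set of cells which the curve meets. It is a long-standing question whether the zone of a circle has $O(n)$ edges; the best bound has been $O(n\alpha(n))$, where $\alpha$ is the inverse Ackermann function. We prove the linear bound, with an absolute constant, for every conic. We also prove it for every fixed real algebraic curve and every fixed compact $C^2$ arc with nonvanishing curvature. The method is to organize the points where the lines meet the curve into a binary tree. For any such tree, only linearly many vertices of the zone are compatible with the tree, while for a random tree a fixed proportion of the relevant vertices are.
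\end{abstract}

\maketitle

\tableofcontents

A set of $n$ lines cuts the plane into open convex cells. The \textbf{zone} of a curve $C$ is the set of cells which meet $C$, and the \textbf{complexity} of the zone is the sum of the numbers of edges of these cells. When $C$ is itself a line, the Zone Theorem of Chazelle, Guibas and Lee \cite{CGL} and of Edelsbrunner, O'Rourke and Seidel \cite{EOS} says that the complexity is at most an absolute constant times $n$. This fact is the reason that an arrangement can be built, one line at a time, in quadratic time.

The next curve to try is a circle. Here the known bound is $O(n\alpha(n))$, where $\alpha$ is the inverse Ackermann function. It is proved by listing the edges of the zone in order and observing that the list is a Davenport--Schinzel sequence of order three. Such sequences really can have superlinear length, and so can the lower envelopes of line segments which they describe. Whether the factor $\alpha(n)$ is present in the zone of a circle has been open since the early 1990's.

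We show that it is not. The difficult vertices of the zone are crossings of two chords, so each is determined by four points on the curve. We view the points of the curve as the ends of a tree of dyadic intervals, and sort the vertices by how their four points sit in this tree. The proof then has two parts. First, whichever tree we use, only $O(n)$ vertices are \textbf{level} or \textbf{rising} with respect to it. No distances enter this part. Second, if the tree is shifted at random, then every vertex, with a bounded number of exceptions in each cell, has a fixed positive chance of being level or rising, possibly after a reflection of the plane. This part rests on one inequality which locates the crossing of two chords.

The reader should know what is not proved here. The question has also been asked for an arbitrary convex curve. Our inequality needs some control on the curvature, and we do not settle that more general question. For curves other than conics, our constants depend on the curve.

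The bound $O(n\alpha(n))$ is due to Edelsbrunner, Guibas, Pach, Pollack, Seidel and Sharir \cite{EGPPSS}; see also Bern, Eppstein, Plassmann and Yao \cite{BEPY} and the book \cite{SA}. It relies on the work of Hart and Sharir \cite{HS}, whose superlinear sequences were realized by segments by Wiernik and Sharir \cite{WS}. The closest earlier work is that of Nivasch \cite{Niv}. He points out that $n\alpha(n)$ is the true order for pseudolines, so that a linear bound must use geometry. He proves that one of the Hart--Sharir sequences cannot occur in the zone of a circle, and he shows that the linear bound would follow from a conjecture about the structure of all superlinear Davenport--Schinzel sequences. We do not use that conjecture, or any bound on such sequences. Three of our devices are standard. The charging in Proposition~\ref{Reduction} is of the kind used to prove the Zone Theorem. Randomly shifted dyadic intervals are familiar from, for example, \cite{Arora}. Lemma~\ref{Branching} is the count which underlies the decomposition of a tree into long paths, as in \cite{BF}.

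\section{Lines and Convex Graphs} \label{Setup}

It is convenient to replace the circle by the graph of a function. A \textbf{bowl} is the graph $\Gamma$ of a $C^1$ function $\phi : \RR \to \RR$ whose derivative is an increasing bijection of $\RR$. The main example is the parabola $y=x^2$. In this section, we isolate the vertices of the zone of a bowl which are hard to count.

Let $\LL$ be a set of $n \geq 2$ lines. For each cell $F$ in the zone of $\Gamma$, fix a number $g(F)$ such that $(g(F), \phi(g(F))) \in F$. If we move the lines slightly, these points stay in distinct cells, and none of these cells loses an edge. In proving upper bounds, we may therefore assume that $\LL$ is in \textbf{general position}: no line is vertical or tangent to $\Gamma$, no two are parallel or meet on $\Gamma$, and no three are concurrent. We do so from now on, and we identify each line with the affine function of which it is the graph. The lines cut $\Gamma$ into at most $2n+1$ pieces, so the zone has at most $2n+1$ cells.

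The set where $\ell > \phi$ is either empty or a bounded open interval $(a(\ell), b(\ell))$, which we call the \textbf{span} of $\ell$. We say that $\ell$ \textbf{starts} at $a(\ell)$, \textbf{ends} at $b(\ell)$, and \textbf{spans} each point in between. The numbers $g(F)$ are never endpoints of spans. We will use the following observation constantly:
\begin{equation} \label{Below}
\text{a cell $F$ of the zone lies below $\ell$ if $\ell$ spans $g(F)$, and above $\ell$ otherwise.}
\end{equation}

Suppose that $\ell$ and $m$ cross above $\Gamma$, at abscissa $c$, and that $m$ has the larger slope. Then $m<\ell$ to the left of $c$ and $m>\ell$ to the right, so
\begin{equation} \label{Interlace}
a(\ell) < a(m) < c < b(\ell) < b(m).
\end{equation}
Conversely, if $a(\ell)<a(m)<b(\ell)<b(m)$, then $\ell-m$ is positive at $a(m)$ and negative at $b(\ell)$. Thus the lines cross above $\Gamma$, and $m$ has the larger slope.

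A \textbf{ceiling vertex} is a crossing $v$ of two lines of $\LL$ such that $v$ is above $\Gamma$ and the cell $F_v$ immediately below $v$ belongs to the zone. We say that $v$ is a ceiling vertex of $F_v$. We write $c_v$ for the abscissa of $v$, and $g_v$ for $g(F_v)$. The line of smaller slope through $v$ is the \textbf{left line} $\ell_v$, with span $(a_v,b_v)$. The other is the \textbf{right line} $\ell'_v$, with span $(a'_v,b'_v)$. By \eqref{Below} and \eqref{Interlace},
$$a_v < a'_v < g_v < b_v < b'_v.$$
In particular, $g_v$ lies in a bounded piece of $\Gamma$, so fewer than $2n$ cells have ceiling vertices.

\begin{prop} \label{Reduction}
If there are $N$ ceiling vertices, then the complexity of the zone of $\Gamma$ is at most $N+16n$.
\end{prop}

\begin{proof}
A \textbf{corner} is a pair $(F,v)$, where $F$ is a cell of the zone and $v$ is a vertex of $F$. For each line $\ell$, call the components of $\{x : \ell(x) \neq \phi(x)\}$ the \textbf{intervals of $\ell$}. There are at most three. Given a corner $(F,v)$, let $\ell$ and $m$ be the lines through $v$, and let $I$ and $J$ be the intervals of $\ell$ and of $m$ which contain $g(F)$.

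Suppose first that one of these contains the other, say $I \subseteq J$. All cells $F'$ of the zone with $g(F') \in I$ lie on the same side of $\ell$ as $F$ does, and on the same side of $m$. Their edges on $\ell$ therefore all lie in one ray issuing from $v$. So $v$ is the leftmost or the rightmost point of the union of these edges, and $F$ is the cell to which the adjacent edge belongs. Each pair $(\ell,I)$ thus accounts for at most two corners, giving at most $6n$ in all.

Now suppose that neither of $I$ and $J$ contains the other. If both are bounded, then they are interlacing spans, so $v$ is a ceiling vertex and $F=F_v$. If exactly one is bounded, then $F$ is below one line and above the other, so $v$ is the leftmost or rightmost vertex of $F$. If both are unbounded, then $F$ is above both lines, and one span lies on each side of $g(F)$. The slopes of the two lines are then on opposite sides of $\phi'(g(F))$, so $v$ is the unique point of $\overline{F}$ which minimizes $y-\phi'(g(F))x$. These last two cases give at most three corners in each cell.

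A cell has at most one more edge than it has vertices. So the complexity is at most $N+6n+4(2n+1) \leq N+16n$.
\end{proof}

\section{Statement of Results} \label{Results}

We need one more definition. Take real numbers $a<a'<b<b'$, and let $c$ be the abscissa where the lines with spans $(a,b)$ and $(a',b')$ cross. Set
$$A=a'-a, \qquad M=b-a', \qquad B=b'-b.$$
For a positive integer $\kappa$, we call the bowl \textbf{$\kappa$-regular} if, for all such numbers,
$$A \leq M \leq B \ \Longrightarrow\ c-a' \leq \kappa A \qquad \text{and} \qquad B \leq M \leq A \ \Longrightarrow\ b-c \leq \kappa B.$$
In words, two chords which start close together and end far apart must cross soon after they start. The reflection $x \mapsto -x$ exchanges the two conditions.

\begin{ex} \label{Parabola}
On the parabola, the line with span $(a,b)$ exceeds $x^2$ by $(x-a)(b-x)$. Solving $(c-a)(b-c)=(c-a')(b'-c)$ gives
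$$c-a'=\frac{AM}{A+B}, \qquad b-c=\frac{BM}{A+B}.$$
So the parabola is $1$-regular.
\end{ex}

\begin{Theorem} \label{Main}
In any arrangement of $n$ lines, the zone of a $\kappa$-regular bowl has complexity at most $(92\kappa+128)n$. In particular, the zone of a parabola has complexity at most $220n$.
\end{Theorem}

We have not tried to optimize the constants. In the appendix, we deduce the next two theorems by projective transformations.

\begin{Theorem} \label{Conics}
There is an absolute constant $K_0$ such that, in any arrangement of $n$ lines, the zone of any circle, or any other conic, has complexity at most $K_0 n$.
\end{Theorem}

The order of growth is optimal, since a single cell can have $n$ edges.

\begin{Theorem} \label{Curves}
Let $C$ be a real algebraic plane curve, or a compact $C^2$ arc or closed curve with nowhere vanishing curvature. There is a constant $K_C$ such that, in any arrangement of $n$ lines, the zone of $C$ has complexity at most $K_C n$.
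\end{Theorem}

Theorem~\ref{Conics} has an intrinsic meaning in hyperbolic geometry.

\begin{cor}
In an arrangement of $n$ geodesics in the hyperbolic plane, the unbounded cells have at most $K_0 n$ sides in total.
\end{cor}

\begin{proof}
In the Klein model, geodesics are chords of the unit circle. Every unbounded cell meets the concentric circle of radius $r$ once $r<1$ is close enough to $1$.
\end{proof}

\section{The Dyadic Tree} \label{Tree}

Fix a real number $\tau$ which is smaller than all the endpoints of the spans. A \textbf{dyadic interval} is an interval $[\tau+j2^k,\ \tau+(j+1)2^k)$ with $j, k \in \ZZ$. Each dyadic interval $U$ is the union of a left half $U^-$ and a right half $U^+$, which are again dyadic. Two dyadic intervals are nested or disjoint. Thus they form a binary tree, which serves the real line much as the Bruhat--Tits tree serves a valued field. For $\tau<x<y$, we write $x \vee y$ for the smallest dyadic interval containing $x$ and $y$. It is the only dyadic interval with $x$ in its left half and $y$ in its right half.

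A \textbf{node} is a dyadic interval such that some line of $\LL$ starts in each of its halves. The \textbf{height} of a node $U$ is the largest $h$ for which there is a chain of nodes $U=U_h \supsetneq \cdots \supsetneq U_1$. Distinct nodes of equal height are disjoint, and a node of height $h$ contains nodes of every height from $1$ to $h$. Call a dyadic interval \textbf{$h$-branching} if each of its halves contains a node of height $h$.

\begin{lemma} \label{Branching}
There are at most $n$ nodes. There are at most $n$ pairs $(h,Y)$ such that $Y$ is $h$-branching.
\end{lemma}

\begin{proof}
Given $k \geq 1$ distinct points, or $k$ disjoint dyadic intervals, at most $k-1$ dyadic intervals contain one of them in each half. This is because a binary tree with $k$ leaves has $k-1$ branch points. Applied to the starting points, this gives the first claim. Applied to the nodes of height $h$, it shows that there are no more $h$-branching intervals than nodes of height $h$. Now sum over $h$.
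\end{proof}

To a ceiling vertex $v$ we attach the node
$$U_v = a_v \vee a'_v.$$
So $\ell_v$ starts in $U_v^-$ and $\ell'_v$ starts in $U_v^+$. The number $\tau$ will remain fixed until Section~\ref{Random}.

\section{Lemmas on Ceiling Vertices}

We collect three facts about pairs of ceiling vertices. They hold for every bowl.

\begin{lemma} \label{Order}
Let $v$ and $w$ be ceiling vertices with $c_v<c_w$. Let $\ell \in \LL$ pass through $v$ and span $g_w$, and let $m \in \LL$ pass through $w$ and span $g_v$. Then $a(m) \leq a(\ell)$ and $b(m) \leq b(\ell)$. In particular, if $F_v=F_w$ and $c_v<c_w$, then
\begin{equation} \label{SameCell}
a'_w \leq a_v \qquad \text{and} \qquad b'_w \leq b_v.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\ell \neq m$. By \eqref{Below}, we have $\ell \leq m$ at $c_v$ and $m \leq \ell$ at $c_w$. So $\ell$ has the larger slope, and the lines cross at an abscissa in $[c_v,c_w]$. The function $\min(\ell,m)-\phi$ is concave, and it is positive at $c_v$ and at $c_w$. Hence the crossing is above $\Gamma$, and \eqref{Interlace} applies with the roles of $\ell$ and $m$ exchanged. For the last statement, take $\ell=\ell_v$ and $m=\ell'_w$.
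\end{proof}

\begin{lemma} \label{SameLine}
Let $v$ and $w$ be ceiling vertices with $c_v<c_w$. If they have the same left line, then $g_v<a'_w$. If they have the same right line, then $b_v<g_w$.
\end{lemma}

\begin{proof}
Suppose that $\ell_v=\ell_w$. The line $\ell'_w$ has larger slope than this line and meets it at $w$, so $\ell'_w$ passes strictly below $v$. By \eqref{Below}, it does not span $g_v$. Since $b'_w>b_w=b_v>g_v$, we must have $a'_w>g_v$. The second statement is the mirror image of the first.
\end{proof}

\begin{lemma} \label{SameNode}
Let $v$ and $w$ be ceiling vertices with $U_v=U_w$. If each of $\ell_v$, $\ell'_v$, $\ell_w$ and $\ell'_w$ spans both $g_v$ and $g_w$, then $v=w$.
\end{lemma}

\begin{proof}
If $c_v<c_w$, then Lemma~\ref{Order} gives $a'_w \leq a_v$. This is impossible, since $a_v$ is in the left half of the common node and $a'_w$ is in the right half. In the same way $c_w<c_v$ is impossible. So $c_v=c_w$. By \eqref{Below}, each of $v$ and $w$ is on or below the lines through the other, so $v=w$.
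\end{proof}

\section{Level Vertices}

Define the \textbf{apex} of a line $\ell$ with nonempty span to be the midpoint of $a(\ell) \vee b(\ell)$. A ceiling vertex is \textbf{level} if its two lines have the same apex.

\begin{prop} \label{Level}
There are at most $2n$ level vertices.
\end{prop}

\begin{proof}
If $v$ is level, then the common apex lies in $[a'_v,b_v]$, and so it lies in $[a'_v,g_v]$ or in $[g_v,b_v]$. By Lemma~\ref{SameLine}, the intervals $[a'_v,g_v]$ are pairwise disjoint as $v$ runs over the ceiling vertices with a given left line. At most one of them contains the apex of that line. So the first alternative holds for at most $n$ level vertices. Likewise, the intervals $[g_v,b_v]$ belonging to a given right line are pairwise disjoint, so the second holds for at most $n$.
\end{proof}

\section{Rising Vertices}

A ceiling vertex $v$ is \textbf{rising} if
\begin{itemize}
\item[(R1)] every line which spans $g_v$ starts to the left of $\sup U_v$, and
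\item[(R2)] $b_v \geq \sup U_v$.
\end{itemize}
This section is devoted to the following bound, which is the heart of the paper.

\begin{prop} \label{Rising}
There are at most $11n$ rising vertices.
\end{prop}

We order the vertices of a cell, and the vertices on a line, from left to right. The first lemma explains the name: along the ceiling of a cell, the nodes of the rising vertices climb the tree.

\begin{lemma} \label{Climb}
If $v$ and $w$ are rising vertices of the same cell and $c_v<c_w$, then $U_v \subseteq U_w^+$.
\end{lemma}

\begin{proof}
By \eqref{SameCell}, and by (R1) for $w$, we have $a'_w \leq a_v<a'_v<\sup U_w$. Since $a'_w \in U_w^+$, both $a_v$ and $a'_v$ lie in $U_w^+$.
\end{proof}

Call a rising vertex $v$ \textbf{trapped} if $g_v \in U_v$. Otherwise $g_v \geq \sup U_v$, and we call $v$ \textbf{free}.

\begin{lemma} \label{Trapped}
There are at most $3n$ trapped vertices.
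\end{lemma}

\begin{proof}
Discard the last rising vertex of each cell; this removes at most $2n$ vertices. By Lemma~\ref{Branching}, it is enough to show that the remaining trapped vertices have distinct nodes. Suppose that two of them, $v$ and $w$, have the same node $U$. They belong to different cells by Lemma~\ref{Climb}, and we may assume that $g_v<g_w$.

The lines $\ell_v$ and $\ell'_v$ start before $g_v$. So does $\ell_w$, because it starts in $U^-$ while $a'_v \in U^+$. By (R2), all three end after $g_w$. So these three lines span both $g_v$ and $g_w$. By Lemma~\ref{SameNode}, the fourth line $\ell'_w$ does not span $g_v$. Hence $F_v$ lies below $\ell_w$ and above $\ell'_w$. It follows that every point of $\overline{F_v}$, other than possibly $w$ itself, is strictly to the left of $w$.

Let $u$ be a rising vertex of $F_v$ which comes after $v$. Then $u \neq w$, because $F_u \neq F_w$, so $c_u<c_w$. By Lemma~\ref{Climb}, $U \subseteq U_u^+$. Therefore
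$$a_u < \inf U \qquad \text{and} \qquad b_u \geq \sup U_u \geq \sup U,$$
so $\ell_u$ spans $g_w$. We have already seen that $\ell_w$ spans $g_u=g_v$. Lemma~\ref{Order} now gives $a_w \leq a_u<\inf U$, contradicting $a_w \in U$.
\end{proof}

Many free vertices can share a node, so we cannot charge them to nodes. We will charge them to the pairs $(h,Y)$ of Lemma~\ref{Branching}. Let $v$ be free, and let $h$ be the height of $U_v$. A \textbf{witness} for $v$ is an $h$-branching interval $Y$ such that
$$U_v \subseteq Y, \qquad g_v \in Y, \qquad b_v \geq \sup Y.$$

\begin{lemma} \label{Witness}
At most $2n$ free vertices have a witness.
\end{lemma}

\begin{proof}
Let $v$ have a witness, let $Y$ be its smallest witness, and let $h$ be the height of $U_v$. We have $U_v \neq Y$, since $Y$ properly contains a node of height $h$. So $U_v$ lies in a half $H$ of $Y$. We claim that the triple $(h,Y,H)$ determines $v$. The result then follows from Lemma~\ref{Branching}.

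Let $v$ and $w$ give the same triple. Suppose first that $U_v=U_w$. The four lines through $v$ and $w$ start in this node, and hence before $g_v$ and $g_w$, as both vertices are free. They end at or after $\sup Y$, and hence after $g_v$ and $g_w$. By Lemma~\ref{SameNode}, $v=w$.

Otherwise $U_v$ and $U_w$ are disjoint, since they have the same height. Say that $U_v$ is on the left. The line $\ell_w$ starts at or after $\sup U_v$, so by (R1) it does not span $g_v$. But $b_w \geq \sup Y>g_v$. Hence
$$a_v<g_v<a_w.$$
Let $Y'$ be the smallest dyadic interval containing $U_v$ and $U_w$. These two nodes lie in different halves of $Y'$, so $Y'$ is $h$-branching. By the displayed inequality, $g_v \in Y'$. Finally $Y' \subseteq H \subsetneq Y$, so $b_v \geq \sup Y'$. Thus $Y'$ is a smaller witness for $v$, which is a contradiction.
\end{proof}

It remains to produce witnesses. The \textbf{predecessor} of a free vertex $v$ is the last free vertex before $v$ which has the same left line as $v$. At most $n$ free vertices have no predecessor, and distinct vertices have distinct predecessors.

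\begin{lemma} \label{Pair}
Let $v$ and $w$ be distinct free vertices of the same cell, with predecessors $p$ and $q$. Then at least one of $p$ and $q$ has a witness.
\end{lemma}

\begin{proof}
We first locate $p$. Since $p$ is free, Lemma~\ref{SameLine} gives
$$a_v=a_p<\sup U_p \leq g_p<a'_v.$$
So $g_p \in U_v$. Moreover, the dyadic interval $U_p$ contains $a_v$ but not $a'_v$, so $U_p \subseteq U_v^-$. In the same way, $g_q \in U_w$ and $U_q \subseteq U_w^-$.

We may assume that $c_v<c_w$. Put $Y=U_w$. By Lemma~\ref{Climb}, $U_v \subseteq Y^+$. Thus
$$U_p \subseteq Y^+, \qquad U_q \subseteq Y^-, \qquad g_p,\ g_q \in Y.$$
The lines $\ell_p=\ell_v$ and $\ell_q=\ell_w$ span $g_v=g_w$, and $g_w \geq \sup Y$ because $w$ is free. So $b_p$ and $b_q$ are both at least $\sup Y$.

Let $h$ be the smaller of the heights of $U_p$ and $U_q$. Each half of $Y$ contains a node of height $h$. So $Y$ is a witness for whichever of $p$ and $q$ has a node of height $h$.
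\end{proof}

\begin{proof}[Proof of Proposition~\ref{Rising}]
Consider the pairs formed by two consecutive free vertices of a cell. A free vertex belongs to at most two such pairs. By Lemma~\ref{Pair}, every pair has a member which either has no predecessor, or has a predecessor with a witness. By Lemma~\ref{Witness}, there are at most $n+2n$ such members. So there are at most $6n$ pairs.

Every free vertex, other than the last one in its cell, is the first member of a pair. So there are at most $8n$ free vertices. Adding the trapped vertices of Lemma~\ref{Trapped} gives $11n$.
\end{proof}

\section{Choosing the Tree} \label{Random}

So far, we have used neither the regularity of $\Gamma$ nor the lengths of the dyadic intervals. We now use both to prove the main theorem.

\begin{TheoremMain}
In any arrangement of $n$ lines, the zone of a $\kappa$-regular bowl has complexity at most $(92\kappa+128)n$.
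\end{TheoremMain}

The case $n=1$ is trivial, so we keep the assumptions of Section~\ref{Setup}. For a ceiling vertex $v$, put
$$A_v=a'_v-a_v, \qquad M_v=b_v-a'_v, \qquad B_v=b'_v-b_v.$$
We say that $v$ \textbf{leans right} if $B_v>M_v$, that it \textbf{leans left} if $A_v>M_v$, and that it is \textbf{balanced} if it does neither. A vertex which leans right is \textbf{narrow} if $M_v \geq 2(\kappa+1)A_v$, and \textbf{wide} otherwise. None of these notions depends on $\tau$.

Let $L$ be a power of $2$ exceeding $8M_v$ for every $v$. Choose $\tau$ uniformly at random from an interval of length $L$ lying to the left of all the spans. If $\lambda$ is a power of $2$ with $2\lambda \leq L$, then the midpoints of the dyadic intervals of length $2\lambda$ form the progression $\tau+\lambda+2\lambda\ZZ$. Call these points \textbf{$\lambda$-midpoints}. Since $\tau$ is uniform modulo $2\lambda$, a given interval of length $d \leq 2\lambda$ contains a $\lambda$-midpoint with probability $d/(2\lambda)$.

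\begin{lemma} \label{Balanced}
There are at most $16n$ balanced vertices.
\end{lemma}

\begin{proof}
Let $v$ be balanced, and let $\lambda$ be the power of $2$ with $2M_v \leq \lambda<4M_v$. With probability more than $1/8$, there is a $\lambda$-midpoint $z$ in $(a'_v,b_v]$. In that event
$$z-a_v \leq A_v+M_v \leq \lambda \qquad \text{and} \qquad b'_v-z<M_v+B_v \leq \lambda.$$
So both lines through $v$ start in $[z-\lambda,z)$ and end in $[z,z+\lambda)$. Both have apex $z$, and $v$ is level. The expected number of level vertices is at most $2n$ by Proposition~\ref{Level}, and the claim follows.
\end{proof}

\begin{lemma} \label{Narrow}
There are at most $44(\kappa+1)n$ narrow vertices.
\end{lemma}

\begin{proof}
Let $v$ be narrow, and let $\lambda$ be the power of $2$ with
$$(\kappa+1)A_v \leq \lambda<2(\kappa+1)A_v.$$
Note that $\lambda<M_v$. With probability more than $1/(4\kappa+4)$, there is a $\lambda$-midpoint $z$ in $(a_v,a'_v]$. In that event $U_v=[z-\lambda,z+\lambda)$, and we check that $v$ is rising.

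Condition (R2) holds because $z+\lambda<a'_v+M_v=b_v$. For (R1), let $\ell$ span $g_v$. By \eqref{Below}, $\ell$ passes through or above $v$, and $v$ is above $\Gamma$. So $\ell$ spans $c_v$. Since $A_v \leq M_v \leq B_v$, regularity gives
$$a(\ell)<c_v \leq a'_v+\kappa A_v=a_v+(\kappa+1)A_v<z+\lambda.$$
This is (R1). The expected number of rising vertices is at most $11n$ by Proposition~\ref{Rising}, and the claim follows.
\end{proof}

\begin{lemma} \label{Wide}
Each cell has at most $\kappa+2$ wide vertices.
\end{lemma}

\begin{proof}
Let $v_0$ be the first wide vertex of a cell $F$, let $g=g(F)$, and let $v_1, \ldots, v_r$ be the subsequent ceiling vertices of $F$ which lean right. We must show that $r \leq \kappa+1$, and we may assume that $r \geq 1$. We abbreviate the subscript $v_i$ to $i$.

For each $i$ we have $B_i>M_i>b_i-g$, so $b'_i-g>2(b_i-g)$. By \eqref{SameCell}, $b'_{i+1} \leq b_i$. Combining these,
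$$b'_r-g \leq 2^{-(r-1)}(b_0-g).$$
On the other hand, \eqref{SameCell} gives $a'_r \leq a_0$, so $M_r>g-a_0>A_0$. As $v_0$ is wide,
$$b'_r-g>B_r>M_r>A_0>\frac{M_0}{2(\kappa+1)}>\frac{b_0-g}{2(\kappa+1)}.$$
Hence $2^{r-1}<2(\kappa+1) \leq 2^{\kappa+1}$, and $r \leq \kappa+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
By Lemmas~\ref{Narrow} and~\ref{Wide}, the number of ceiling vertices which lean right is at most
$$44(\kappa+1)n+2(\kappa+2)n=(46\kappa+48)n.$$
Applying this to the mirror image of $\Gamma$ and $\LL$ gives the same bound for the vertices which lean left. With Lemma~\ref{Balanced}, there are at most $(92\kappa+112)n$ ceiling vertices. Proposition~\ref{Reduction} adds $16n$. Every parabola is affinely equivalent to $y=x^2$, which is $1$-regular by Example~\ref{Parabola}.
\end{proof}

\section{Appendix: Conics and Other Curves}

Here we derive Theorems~\ref{Conics} and~\ref{Curves}. Say that a set $S \subseteq \RR^2$ has \textbf{zone constant $K$} if, for every $n \geq 1$ and every arrangement of $n$ lines, the cells meeting $S$ have at most $Kn$ edges in total. This property passes to subsets, and constants add under finite unions. The Zone Theorem \cite{CGL, EOS} states that lines have an absolute zone constant, which we call $K_1$.

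\begin{lemma} \label{Projective}
Let $S$ have zone constant $K$, and let $T$ be a projective transformation. Then $T(S) \cap \RR^2$ has zone constant $2K+K_1+2$.
\end{lemma}

\begin{proof}
This is clear if $T$ is affine. Otherwise, let $\ell_0$ and $\ell_1$ be the images of the line at infinity under $T$ and $T^{-1}$. Given a set $\LL$ of $n$ lines, let $\LL'$ consist of $\ell_1$ and the lines $T^{-1}(\ell)$ for $\ell \in \LL \setminus \{\ell_0\}$.

The cells of $\LL$ which meet $\ell_0$ have at most $K_1 n$ edges. If a cell $F$ meets $T(S)$ but not $\ell_0$, then $T^{-1}(F)$ is a cell of $\LL'$ which meets $S$, and each edge of $F$ not contained in $\ell_0$ gives an edge of $T^{-1}(F)$. Edges contained in $\ell_0$ are counted at most $2n$ times in all. The total is at most $K_1n+K(n+1)+2n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Conics}]
A degenerate conic is contained in two lines. A nonempty nondegenerate conic is, apart from at most one point, contained in a projective image of the parabola. Apply Theorem~\ref{Main} and Lemma~\ref{Projective}.
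\end{proof}

For other curves we need more regular bowls. Following Beurling and Ahlfors \cite{BA}, we consider increasing bijections $\psi$ of $\RR$ such that
$$Q^{-1} \leq \frac{\psi(x+t)-\psi(x)}{\psi(x)-\psi(x-t)} \leq Q \qquad \text{for all } x \in \RR,\ t>0.$$
Such a function is called \textbf{$Q$-quasisymmetric}.

\begin{lemma} \label{QS}
If $\phi'$ is $Q$-quasisymmetric, then the graph of $\phi$ is $\lceil 16Q^4 \rceil$-regular.
\end{lemma}

\begin{proof}
We use the notation of Section~\ref{Results}. By symmetry, it is enough to treat the case $A \leq M \leq B$. Let $s_A<s_M<s_B$ be the averages of $\phi'$ on $[a,a']$, $[a',b]$ and $[b,b']$. Let $\ell$ and $\ell'$ be the lines with spans $(a,b)$ and $(a',b')$. Then
\begin{align*}
h &:= \ell(a')-\ell'(a')=\frac{AM}{A+M}(s_M-s_A) \leq A(s_M-s_A), \\
h' &:= \ell'(b)-\ell(b)=\frac{MB}{M+B}(s_B-s_M) \geq \frac{M}{2}(s_B-s_M).
\end{align*}
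Therefore
$$c-a'=\frac{Mh}{h+h'} \leq 2A \, \frac{s_M-s_A}{s_B-s_M}.$$
Put $\Delta=\phi'(b+M/2)-\phi'(b)$. We have $\phi' \geq \phi'(b)+\Delta$ on at least half of $[b,b']$, so $s_B-s_M \geq s_B-\phi'(b) \geq \Delta/2$. Cutting $[b-2M,b]$ into four intervals of length $M/2$, we get
$$s_M-s_A \leq \phi'(b)-\phi'(b-2M) \leq (Q+Q^2+Q^3+Q^4)\Delta \leq 4Q^4\Delta.$$
So $c-a' \leq 16Q^4A$.
\end{proof}

\begin{lemma} \label{Arc}
Let $r>1$. Let $f$ be $C^1$ on $[0,\epsilon]$ and $C^2$ on $(0,\epsilon]$, with $f(0)=f'(0)=0$. If $f''(x)/x^{r-2}$ lies between two positive constants on $(0,\epsilon]$, then the graph of $f$ has a zone constant.
\end{lemma}

\begin{proof}
Let $\omega$ equal $f''$ on $(0,\epsilon]$, and $|x|^{r-2}$ at all other $x \neq 0$. Define $\phi$ by $\phi(0)=0$ and $\phi'(x)=\int_0^x \omega$. The graph of $\phi$ is a bowl which contains the graph of $f$.

The ratio of the integrals of $|u|^{r-2}$ over $[x,x+t]$ and over $[x-t,x]$ is a positive continuous function of $x/t$, and it tends to $1$ as $x/t \to \pm\infty$. So it lies between two positive constants. Since $\omega$ is comparable to $|x|^{r-2}$, the function $\phi'$ is quasisymmetric. Apply Lemma~\ref{QS} and Theorem~\ref{Main}.
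\end{proof}

\begin{proof}[Proof of Theorem~\ref{Curves}]
The closure of $C$ in the real projective plane is compact. By Lemma~\ref{Projective}, it is enough to show that each of its points $P$ has a neighborhood in the closure which, in some affine chart, has a zone constant. Such a neighborhood can be taken to consist of $P$ and finitely many short arcs issuing from $P$. We treat the arcs separately. For each one, choose affine coordinates with $P$ at the origin and the arc tangent to the positive $x$-axis.

If $C$ is $C^2$ with nonvanishing curvature, then, after possibly changing the sign of $y$, the arc is a graph to which Lemma~\ref{Arc} applies with $r=2$.

If $C$ is algebraic, then by Puiseux's theorem the arc is either a line segment or, after rescaling $y$, the graph of a convergent series
$$f(x)=x^r\bigl(1+e_1x^{1/q}+e_2x^{2/q}+\cdots\bigr),$$
where $r>1$ is rational and $q$ is a positive integer. A segment has zone constant $K_1$. In the other case, termwise differentiation shows that $f''(x)/x^{r-2} \to r(r-1)$ as $x \to 0$. So Lemma~\ref{Arc} applies once the arc is short enough.
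\end{proof}

\end{document}
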